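\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\chang}{\twoheadrightarrow}
\newcommand{\restr}{\!\upharpoonright\!}
\newcommand{\forces}{\Vdash}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\renewcommand{\L}{\mathbb{L}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ORD}{\mathrm{Ord}}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Term}{Term}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{qn}{Open Question}

\title{Chang's Conjecture for triples without huge cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

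\begin{document}

\begin{abstract}
We show that the three-cardinal Chang's Conjecture
$(\omega_3,\omega_2,\omega_1)\chang(\omega_2,\omega_1,\omega)$
is consistent relative to an almost huge cardinal, where earlier proofs
required a 2-huge cardinal. The same holds with any regular cardinal below the
almost huge cardinal in place of $\omega$. As a consequence, the principle is
strictly weaker in consistency strength than almost hugeness, and under the
same hypothesis it is consistent with Vop\v{e}nka's Principle.
\end{abstract}

\maketitle

\section{Introduction}

Chang's Conjecture strengthens the downward L\"owenheim--Skolem Theorem by
asking for control over the size of a predicate as well as that of the
universe. Its basic instance $(\omega_2,\omega_1)\chang(\omega_1,\omega)$ is
well understood, being equiconsistent with an $\omega_1$-Erd\H{o}s cardinal by
work of Silver and Donder. The version with two predicates,
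\[
(\omega_3,\omega_2,\omega_1)\chang(\omega_2,\omega_1,\omega),
\]
is much harder to obtain. Foreman~\cite{For82} proved it consistent in 1982
from a 2-huge cardinal, by an elaboration of the method that
Kunen~\cite{Kun78} had devised for huge cardinals; see~\cite{For10} for a
survey. Eskew and Shioya~\cite{ES24} have since simplified the construction,
again starting from a 2-huge cardinal.

To our knowledge this hypothesis has never been lowered. Hayut~\cite{Hay17} and
Eskew and Hayut~\cite{EH18} did eliminate huge cardinals from the proofs of
several other forms of Chang's Conjecture, such as
$(\omega_4,\omega_3)\chang(\omega_2,\omega_1)$. In their models, however, a gap
separates the source cardinals from the target cardinals, whereas the principle
for triples moves each of three consecutive cardinals to its predecessor. This
is the behaviour of a 2-huge embedding on its critical sequence, and it has
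remained open whether the principle can be obtained without cardinals of the
huge hierarchy.

We shall show that it can: an almost huge cardinal suffices, with no assumption
on cardinal arithmetic (Theorem~\ref{main}). The proof has two parts. We first
combine three embeddings derived from an almost huge one into a single
embedding $\sigma$, whose domain is not a rank initial segment of the universe
but is sufficiently closed. We then give a forcing which turns the cardinals
moved by $\sigma$ into consecutive ones, and for which the range of $\sigma$
generates a model with a master condition.

The second part bears some resemblance to Brooke-Taylor's proof that
Vop\v{e}nka's Principle is indestructible~\cite{BT11}. There the supply of
embeddings is so large that no prescribed one has to be lifted. One waits until
the name and the condition are known, and then chooses an embedding whose master
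condition lies in a tail of the forcing that is still untouched. Here the choice is
among the liftings of a single embedding. Our $\sigma$ can be lifted using any tail
of a certain product forcing, and we add a collapsing function for each of the
corresponding tail models. Everything to which the argument commits us before
the lifting is chosen lies in a bounded part of the product. The next coordinate
then provides a master condition for the collapses that our model can see, and
the tail beyond it provides the lifting.

Several ingredients are borrowed. The use of collapses computed in inner
models goes back to Kunen~\cite{Kun78} and Foreman~\cite{For82}. Working with
double successors of the critical point, and letting the forcing depend on the
critical point, is due to Hayut and Eskew~\cite{Hay17,EH18}. Term forcing is
due to Laver and the preparatory iteration is in the style of Silver.
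Transferring generics along an ultrapower, and obtaining missing generics from
generic subsets of the successor of the critical point, are techniques of
Woodin. An account of these last four may be found in Cummings~\cite{Cum10}.

\section{Definitions}

\begin{defn}
For an infinite cardinal $\mu$, the principle
\[
(\mu^{+3},\mu^{++},\mu^{+})\chang(\mu^{++},\mu^{+},\mu)
\]
states that for every $F:(\mu^{+3})^{<\omega}\to\mu^{+3}$ there is a set
$Z\subseteq\mu^{+3}$ closed under $F$ such that $|Z|=\mu^{++}$,
$|Z\cap\mu^{++}|=\mu^+$ and $|Z\cap\mu^+|=\mu$.
\end{defn}

By the use of Skolem functions, this is equivalent to the usual formulation in
terms of elementary substructures.

\begin{defn}
Let $j:V\to M$ be an elementary embedding into a transitive class, with critical
point $\rho$. It witnesses that $\rho$ is \emph{almost huge}, \emph{huge} or
\emph{2-huge} if $M$ is closed under sequences of length less than $j(\rho)$, of
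length $j(\rho)$, or of length $j(j(\rho))$ respectively.
\end{defn}

We write $q\leq p$ when $q$ is the stronger condition. A partial order is
\emph{$\lambda$-closed} if every descending sequence of length less than
$\lambda$ has a lower bound. We take $\Col(\nu,\delta)$ to be the set of
functions from ordinals below $\nu$ into $\delta$, ordered by extension. The
term forcing $\Term(\P,\dot\Q)$ consists of the $\P$-names for elements of
$\dot\Q$, taken up to forced equality, with $t'\leq t$ if
$\forces_\P t'\leq t$.

We shall use the following standard facts, in which $\lambda$ is regular and $G$
is $\P$-generic over $V$; see~\cite{Cum10}.
\begin{itemize}
\item[(F1)] (Easton's Lemma) If $\P$ is $\lambda$-cc and $\Q$ is
$\lambda$-closed, then forcing with $\Q$ over $V[G]$ adds no sequences of
length less than $\lambda$.
\item[(F2)] If $\dot\Q$ is forced to be $\lambda$-closed, then
$\Term(\P,\dot\Q)$ is $\lambda$-closed. If $\dot B$ is forced to be dense open
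in $\dot\Q$, then $\{t:\ \forces t\in\dot B\}$ is dense open in
$\Term(\P,\dot\Q)$. In $V[G]$, the map $t\mapsto t^G$ is a projection from
$\Term(\P,\dot\Q)^V$ onto $\dot\Q^G$.
\item[(F3)] If $N$ is a transitive model of ZFC closed under
$\gamma$-sequences and $\P\in N$ is $\gamma^+$-cc, then $N[G]$ is closed under
$\gamma$-sequences in $V[G]$.
\item[(F4)] Suppose $\sigma:N\to N^*$ is elementary, $g$ is generic over $N$ for
$\R$, and $g^*$ is generic over $N^*$ for $\sigma(\R)$. If
$\sigma[g]\subseteq g^*$, then $\sigma$ lifts to an elementary embedding
$N[g]\to N^*[g^*]$ which sends $g$ to $g^*$.
\item[(F5)] If $V_\chi\vDash\mathrm{ZFC}$ and $\P\in Y\prec V_\chi$, then
$Y[G]\prec V_\chi[G]$. If moreover $G\cap Y$ meets every dense open subset of
$\P$ that belongs to $Y$, then $Y[G]\cap\ORD=Y\cap\ORD$.
\end{itemize}

We also need the familiar fact that collapses absorb closed forcing, in a form
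that records where the resulting generic lives.

\begin{lemma}\label{absorb}
Let $\nu$ be regular and let $S$ be a $\nu$-closed partial order of cardinality
at most $\delta$. There is a $\Col(\nu,\delta)$-name for a descending sequence
$\langle s_i:i<\nu\rangle$ in $S$ with the following property. If $V'$ is a
generic extension of $V$, possibly trivial, and $g$ is
$\Col(\nu,\delta)^V$-generic over $V'$, then the sequence determined by $g$
meets every dense subset of $S$ that belongs to $V'$.
\end{lemma}
\begin{proof}
Fix in $V$ a surjection $\pi:\delta\to S$ and a well-order of $S$. Regard $g$ as
a function from $\nu$ to $\delta$. By recursion, let $b_i$ be the first lower
bound of $\langle s_l:l<i\rangle$ in the well-order. Let $s_i=\pi(g(i))$ if
$\pi(g(i))\leq b_i$, and let $s_i=b_i$ otherwise. The sequence
$\langle s_l:l<i\rangle$ is computed from $g\restr i\in V$, so $b_i$ exists.

A condition $p$ of length $i$ determines $b_i$. Given a dense set $B\in V'$,
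choose $\xi$ such that $\pi(\xi)\in B$ and $\pi(\xi)\leq b_i$. Then
$p^\frown\langle\xi\rangle$ forces that $s_i\in B$.
\end{proof}

\section{Almost huge cardinals}

The forcing argument will use only the following kind of embedding.

\begin{defn}\label{ChangEmb}
A \emph{Chang embedding} is an elementary embedding $\sigma:N\to V_\chi$, where
$N$ is transitive and $V_\chi\vDash\mathrm{ZFC}$, together with a cardinal
$\theta\in\ran(\sigma)$, such that the following hold.
\begin{enumerate}
\item The critical point $\rho$ of $\sigma$ and its image $\kappa=\sigma(\rho)$
are inaccessible.
\item $N$ is closed under sequences of length $2^\rho$.
\item $\theta>(2^\kappa)^+$ and $\theta^{2^\kappa}=\theta$.
\item $|\ran(\sigma)\cap\theta|=2^\kappa$ and
$|\ran(\sigma)\cap\theta^+|=(2^\kappa)^+$.
\end{enumerate}
\end{defn}

Note that $N$ has height greater than $\kappa$. If it were also required to be a
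rank initial segment of $V$, then $\rho$ would be huge. We shall obtain the
weaker closure in (2) as an ultrapower, using the embeddings provided by the
next lemma. This is the only place where almost hugeness is used.

\begin{lemma}\label{three}
Let $j:V\to M$ witness that $\rho$ is almost huge, and let $\kappa=j(\rho)$.
Then the following holds in $M$. There are ordinals
$\rho<\zeta<\eta\leq\eta'<\kappa<h\leq\chi<j(\kappa)$ and elementary embeddings
\[
e:V_\eta\to V_{\eta'},\qquad i:V_{\eta'}\to V_{j(\eta')},\qquad
\tau:V_h\to V_\chi
\]
such that
\begin{enumerate}
\item $V_\zeta$, $V_\eta$ and $V_h$ are models of ZFC, and $h$ has cofinality
$\kappa$,
\item $e$ and $i$ have critical point $\rho$, and $i(\rho)=\kappa$,
\item $\tau\restr V_\zeta=i\circ e\restr V_\zeta$, and $\tau(\rho)>h$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the closure of $M$, the cardinal $\kappa$ is inaccessible in $V$, we have
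$V_\kappa=V_\kappa^M$, and $j\restr V_\beta\in M$ for every $\beta<\kappa$.
Since $j$ is the identity on $V_\rho$, we have $V_\rho\prec V_\kappa$, and
applying $j$ gives $V_\kappa\prec V^M_{j(\kappa)}$. Choose
$\rho<\zeta<\eta<\kappa$ with $V_\zeta\prec V_\eta\prec V_\kappa$.

The map $j\restr V_\eta$ witnesses in $V^M_{j(\kappa)}$ that $V_\eta$ embeds
elementarily into some rank initial segment with critical point $\rho$. So there
is such an embedding $e:V_\eta\to V_{\eta'}$ in $V_\kappa$. Let
$i=j\restr V_{\eta'}$ and $k=j(e)$. Then
$k:V^M_{j(\eta)}\to V^M_{j(\eta')}$ is elementary with critical point $\kappa$.
The image $\kappa^*=k(\kappa)=j(e(\rho))$ is inaccessible in $M$ and greater
than $\kappa$.

Let $x=j\restr V_\zeta$, and let $\Phi(x,\kappa)$ be the statement
\begin{quote}
for every $h<\kappa$ with $\dom(x)\subseteq V_h$, the map $x$ extends to an
elementary embedding of $V_h$ into some rank initial segment.
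\end{quote}
This holds in $V^M_{j(\kappa)}$, as witnessed by the maps $j\restr V_h$. As
$x,\kappa\in V^M_{j(\eta)}\prec V^M_{j(\kappa)}$, it also holds in
$V^M_{j(\eta)}$. Therefore $\Phi(k(x),\kappa^*)$ holds in $V^M_{j(\eta')}$.
Since $k$ fixes $V_\zeta$ and all of its elements, $k(x)$ has domain $V_\zeta$,
and for $a\in V_\zeta$,
\[
k(x)(a)=k(x(a))=j(e)(j(a))=j(e(a))=i(e(a)).
\]
In $M$, choose $h$ of cofinality $\kappa$ with $\kappa<h<\kappa^*$ and
$V_h\prec V_{\kappa^*}$. Let $\tau:V_h\to V_\chi$ be an extension of $k(x)$
given by $\Phi(k(x),\kappa^*)$. Then $\tau(\rho)=\kappa^*>h$.
\end{proof}

\begin{prop}\label{exists}
If $\rho$ is almost huge and $\mu<\rho$, then there is a Chang embedding in
$V_\rho$ with critical point greater than $\mu$.
\end{prop}
\begin{proof}
Let $j:V\to M$ and $\kappa$ be as in Lemma~\ref{three}. Being a Chang embedding
is absolute between a universe and its rank initial segments that satisfy ZFC,
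and $V_\rho\prec V^M_{j(\kappa)}$. It therefore suffices to construct in $M$ a
Chang embedding with critical point $\rho$ and rank less than $j(\kappa)$. We
work in $M$, with the objects given by Lemma~\ref{three}.

Let $\gamma=2^\rho$, let $I=H(\gamma^+)\in V_\zeta$, and let
$J=e(I)=H(e(\gamma)^+)$. Both $I$ and $J$ have cardinality less than $\kappa$,
and $\tau(I)=i(J)$. Define
\[
X=\{\tau(f)(i(z)): f\in V_h\text{ is a function with domain }I,\ z\in J\}.
\]
Then $X$ includes $\ran(\tau)$ and $i[J]$. Since $J$ is closed under finite
tuples and $V_h$ satisfies ZFC, the usual Skolem function argument shows that
$X\prec V_\chi$. Let $\sigma:N\to X$ be the inverse of the transitive collapse,
and let $\theta=\tau(2^\kappa)$. We verify the clauses of
Definition~\ref{ChangEmb}.

For (1), we claim that $X\cap i(J)=i[J]$. Suppose that
$\tau(f)(i(z))\in i(J)=\tau(I)$. We may assume that $f$ maps $I$ into $I$, so
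that $f\in V_\zeta$. Then
\[
\tau(f)(i(z))=i(e(f))(i(z))=i\big(e(f)(z)\big)\in i[J].
\]
As $J$ and $i(J)$ are transitive, it follows that $\sigma\restr J=i\restr J$. In
particular $\sigma$ has critical point $\rho$, and $\sigma(\rho)=\kappa$.

For (2), let $x_\xi=\tau(f_\xi)(i(z_\xi))$ be an element of $X$ for each
$\xi<\gamma$. The sequence $\vec f=\langle f_\xi:\xi<\gamma\rangle$ belongs to
$V_h$, because $h$ has cofinality $\kappa$. The sequences
$\vec z=\langle z_\xi:\xi<\gamma\rangle$ and $u=e\restr\gamma$ belong to $J$.
Hence $X$ contains the function $y$ with domain $i(\gamma)$ given by
\[
y(b)=\Big(\tau(\vec f\,)\big(i(u)(b)\big)\Big)\big(i(\vec z\,)(b)\big).
\]
For $\xi<\gamma$ we have $i(u)(i(\xi))=i(e(\xi))=\tau(\xi)$, and so
$y(i(\xi))=x_\xi$. Since $\sigma$ agrees with $i$ on $\gamma+1$, the sequence
$\langle\sigma^{-1}(x_\xi):\xi<\gamma\rangle$ is equal to $\sigma^{-1}(y)$, and
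so lies in $N$.

For (3), note that $\theta=2^{\tau(\kappa)}$ and that
$\tau(\kappa)>\tau(\rho)>h>(2^\kappa)^+$.

For (4), let $\lambda$ be either $2^\kappa$ or $(2^\kappa)^+$, so that
$\tau(\lambda)$ is $\theta$ or $\theta^+$ respectively. The set
$X\cap\tau(\lambda)$ includes $\tau[\lambda]$. Each of its elements has the form
$\tau(f)(i(z))$ for some $f:I\to\lambda$, so its cardinality is at most
$\lambda^{|I|}\cdot|J|=\lambda$.
\end{proof}

\section{Collapses from tail models}

We shall prove the following forcing theorem.

\begin{thm}\label{forcing}
Suppose that there is a Chang embedding $\sigma:N\to V_\chi$ with critical point
$\rho$, and that $\mu<\rho$ is regular. Then there is a partial order
$\Q\in V_\chi$, adding no sequences of length less than $\mu$, such that some
condition in $\Q$ forces
$(\mu^{+3},\mu^{++},\mu^{+})\chang(\mu^{++},\mu^{+},\mu)$.
\end{thm}

For this section and the next we fix $\sigma$, $\rho$, $\kappa$, $\theta$ and
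$\mu$. We set
\[
\gamma=2^\rho,\qquad\delta=2^\kappa,\qquad
\lambda_1=\gamma^+,\qquad\lambda_2=\delta^+,\qquad\lambda_3=\theta^+.
\]
These cardinals, and $\rho^+$, are always to be computed in $V$. By its closure,
$N$ computes $\gamma$ and $\lambda_1$ correctly, so $\sigma(\gamma)=\delta$ and
$\sigma(\lambda_1)=\lambda_2$.

We begin with a preparation. Let $\langle\P_\nu:\nu\leq\kappa+1\rangle$ be the
reverse Easton iteration which is trivial except at inaccessible stages $\nu$
with $\mu<\nu\leq\kappa$. At such a stage it forces with $\A_\nu$, the product
of $(2^\nu)^+$ copies of $\Col(\nu^+,2^\nu)$ with supports of size at most
$\nu$, as computed in the extension by $\P_\nu$.

For such $\nu$ we have $|\P_\nu|\leq\nu$, so $\P_\nu$ changes neither $\nu^+$
nor $2^\nu$. The forcing $\A_\nu$ is $\nu^+$-directed-closed, and it is
$(2^\nu)^+$-cc by the $\Delta$-system lemma. By the standard factorisation of
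reverse Easton iterations, the part of the iteration after stage $\rho$ is
$\lambda_1$-closed in the extension by $\P_{\rho+1}$. The model $N$ computes
$\P_{\rho+1}$ correctly, and $\sigma(\P_{\rho+1})=\P_{\kappa+1}$.

We write $G_\nu$ for the generic for $\P_\nu$, and
$D=\langle d_\xi:\xi<\lambda_1\rangle$ for the generic for $\A_\rho$. Thus each
$d_\xi$ is a surjection from $\rho^+$ onto $\gamma$.

\begin{defn}
For $\xi<\lambda_1$, the \emph{$\xi$th tail model} is
\[
V^\xi=V[G_\rho]\big[D\restr[\xi,\lambda_1)\big].
\]
In $V[G_\rho]$, let
$\T_\xi=\Term\big(\A_\rho\restr[\xi,\lambda_1),\dot\Col(\lambda_1,\delta)\big)$.
Let $\T$ be the set of sequences $t=\langle t_\xi:\xi<\ell\rangle$ in
$V[G_\rho]$ with $\ell<\lambda_1$ and $t_\xi\in\T_\xi$ for all $\xi<\ell$. For
$t\in\T$, let $t^D=\langle t_\xi^D:\xi<\ell\rangle$, and let
\[
\K=\{t^D:t\in\T\}.
\]
In both $\T$ and $\K$, one sequence extends another if it is at least as long
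and is at least as strong in each coordinate of the other.
\end{defn}

Thus $\K$ is a product of the partial orders $\Col(\lambda_1,\delta)^{V^\xi}$,
one for each tail model. In $V[G_\rho]$, the order $\T$ is $\lambda_1$-closed,
and has cardinality $\delta^{\lambda_1}=\delta$.

\begin{lemma}\label{proj}
In $V[G_{\rho+1}]$ the following hold.
\begin{enumerate}
\item If $t\in\T$, $k\in\K$ and $k\leq t^D$, then $k=(t')^D$ for some
$t'\leq t$. In particular $t\mapsto t^D$ is a projection from $\T$ onto $\K$.
\item For each $\xi<\lambda_1$, taking the $\xi$th coordinate is a projection
from $\K$ onto $\Col(\lambda_1,\delta)^{V^\xi}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), write $k=s^D$. For $\xi$ in the domain of $t$, let $t'_\xi$ be a name
which is equal to $s_\xi$ if $s_\xi$ extends $t_\xi$, and to $t_\xi$ otherwise.
This is a name for the forcing $\A_\rho\restr[\xi,\lambda_1)$. For the remaining
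$\xi$ in the domain of $s$, let $t'_\xi=s_\xi$.

For (2), where a missing coordinate is read as the empty condition, note that we
may lengthen an element of $\T$, and replace one of its coordinates by any
element of $\T_\xi$, without leaving $\T$.
\end{proof}

The forcing for Theorem~\ref{forcing} is
\[
\Q=\P_{\kappa+1}*\dot\K*\dot\C*\check\L,
\]
where $\C$ is $\Col(\lambda_2,\theta)$ as computed in the extension by
$\P_{\kappa+1}*\dot\K$, and $\L=\Col(\mu,\rho^+)^V$.

\begin{lemma}\label{cards}
The forcing $\Q$ adds no sequences of length less than $\mu$, and it forces that
$\lambda_1=\mu^+$, $\lambda_2=\mu^{++}$ and $\lambda_3=\mu^{+3}$.
\end{lemma}
\begin{proof}
The forcing $\P_{\rho+1}$ is $\mu^+$-closed and $\lambda_1$-cc. It preserves
$\rho^+$ and makes $\lambda_1$ its successor.

Let $\R$ be the quotient $\P_{\kappa+1}/G_{\rho+1}$. In $V[G_\rho]$, the product
$\Term(\A_\rho,\dot\R)\times\T$ is $\lambda_1$-closed and $\A_\rho$ is
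$\lambda_1$-cc. By (F1), this product adds no sequences of length less than
$\lambda_1$ over $V[G_{\rho+1}]$. It projects onto $\R\times\K$ by (F2) and
Lemma~\ref{proj}, so the same is true of $\R\times\K$.

The forcing $\P_{\kappa+1}*\dot\K$ is $\lambda_2$-cc and has a dense subset of
cardinality $\lambda_2$. It collapses $\delta$ to $\lambda_1$, by
Lemma~\ref{proj}(2). So in the resulting extension $\lambda_2=\lambda_1^+$, and
counting names shows that $\theta^{\delta}=\theta$ still holds. Hence $\C$ is a
$\lambda_2$-closed forcing of cardinality $\theta$, and it makes $\lambda_3$ the
successor of $\lambda_2$. Finally, $\L$ is still $\mu$-closed, has cardinality
$\rho^+$, and collapses $\rho^+$ to $\mu$.
\end{proof}

\section{Master conditions}

The set witnessing Chang's Conjecture will be $Y\cap\lambda_3$, where
\[
Y=\{\sigma(f)(\rho): f\in N\text{ is a function with domain }\rho\}.
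\]

\begin{lemma}\label{hull}
The set $Y$ has the following properties.
\begin{enumerate}
\item $\ran(\sigma)\cup\{\rho\}\subseteq Y\prec V_\chi$, and $Y$ is closed under
$\rho$-sequences.
\item $|Y\cap\delta|=\gamma$, $|Y\cap\lambda_2|=\lambda_1$ and
$|Y\cap\lambda_3|=\lambda_2$.
\item $\gamma\subseteq Y$, and $Y\cap\lambda_1$ is an ordinal
$\alpha<\lambda_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The inclusion in (1) comes from the constant functions and the identity, and
elementarity from Skolem functions in $N$. Given functions $f_\nu\in N$ for
$\nu<\rho$, the sequence $\vec f$ of them lies in $N$. The sequence
$\langle\sigma(f_\nu)(\rho):\nu<\rho\rangle$ is definable from $\sigma(\vec f\,)$
and $\rho$, so it lies in $Y$.

For (2), let $\beta\in N$ be an ordinal. Then $Y\cap\sigma(\beta)$ includes
$\sigma[\beta]$, and each of its elements is $\sigma(f)(\rho)$ for some
$f:\rho\to\beta$. So its cardinality lies between $|\beta|$ and $|\beta|^\rho$.
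Apply this to $\gamma$, to $\lambda_1$, and to $\sigma^{-1}(\lambda_3)$. The
last has cardinality $\lambda_2$ by Definition~\ref{ChangEmb}(4), and each of
$\gamma$, $\lambda_1$ and $\lambda_2$ is equal to its own $\rho$th power.

For (3), every $A\subseteq\rho$ is equal to $\sigma(A)\cap\rho$ and so belongs to
$Y$. As $Y$ contains a bijection between $\mathcal P(\rho)$ and $\gamma$, we get
$\gamma\subseteq Y$. Hence $Y\cap\lambda_1$ is an ordinal, and it has
cardinality $\gamma$ by (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{forcing}]
Suppose towards a contradiction that every condition of $\Q$ forces the failure
of the principle. The forcing $\Q$ is definable from $\mu$, $\rho$, $\kappa$ and
$\theta$, so we may take it to belong to $Y$. By elementarity, $Y$ contains a
name $\dot F$ which is forced to be a counterexample.

We shall choose a generic $G$ for $\Q$ one factor at a time, each time below a
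condition defined in the extension constructed so far, in such a way that
\begin{equation}
Y[G]\cap\ORD=Y\cap\ORD.\tag{$*$}
\end{equation}
This suffices. Indeed $Y\cap\lambda_3$ is then closed under $\dot F^G$, and by
Lemmas~\ref{cards} and~\ref{hull} it has the three cardinalities required in
$V[G]$.

\medskip
\emph{Step 1: the iteration below $\kappa$.}
Let $G_{\rho+1}=G_\rho*D$ be any generic for $\P_{\rho+1}$. Every antichain of
$\P_{\rho+1}$ that belongs to $Y$ has size at most $\gamma$, and so is a subset
of $Y$. By (F5), $Y[G_{\rho+1}]$ has the same ordinals as $Y$.

Since $\P_\rho\subseteq Y$ has size $\rho$, a name for a $\rho$-sequence of
elements of $Y$ is determined by a $\rho$-sequence from $Y$. Hence $Y[G_\rho]$
is closed under $\rho$-sequences in $V[G_\rho]$. Since $\A_\rho$ is
$\rho^+$-closed, $Y[G_{\rho+1}]$ is likewise closed under $\rho$-sequences in
$V[G_{\rho+1}]$.

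Work in $V[G_{\rho+1}]$, and let $\E=\P_\kappa/G_{\rho+1}$. This is a
$\lambda_1$-closed forcing of cardinality $\kappa$, and $2^\kappa=\delta$. So
$Y[G_{\rho+1}]$ contains at most $|Y\cap\delta|=\rho^+$ subsets of $\E$. Using
the closure of $Y[G_{\rho+1}]$ at limit stages, build a descending
$\rho^+$-sequence in $\E\cap Y[G_{\rho+1}]$ that meets every dense subset of
$\E$ in $Y[G_{\rho+1}]$. Extend $G_{\rho+1}$ to a generic $G_\kappa$ containing
a lower bound of this sequence. Then
\[
Y[G_\kappa]\cap\ORD=Y\cap\ORD.
\]
Conditions in $\P_\rho$ have bounded support, so by (F4) the embedding $\sigma$
lifts in $V[G_\kappa]$ to
\[
\sigma_1:N[G_\rho]\to V_\chi[G_\kappa].
\]

\medskip
\emph{Step 2: choosing a tail.}
Let $S=\T\cap Y[G_\rho]$. In $V[G_\rho]$ this is a $\rho^+$-closed partial order
of cardinality at most $\gamma$, and each of its elements has length less than
$\alpha$.

The set of all $\sigma_1(f)(\rho)$ with $f\in N[G_\rho]$ is an elementary
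submodel of $V_\chi[G_\kappa]$. It includes $Y$ and contains $G_\kappa$, so it
includes $S$. Working in $V[G_\kappa]$, choose for each $t\in S$ a function
$f_t\in N[G_\rho]$ with $\sigma_1(f_t)(\rho)=t$, and let
\[
U=\{A\in\mathcal P(\rho)^{N[G_\rho]}:\rho\in\sigma_1(A)\}.
\]
Both $U$ and the map $t\mapsto f_t$ are subsets of $V[G_\rho]$ of cardinality at
most $|\gamma|$. Since $\E$ is $\lambda_1$-closed and $\A_\rho$ is
$\lambda_1$-cc, there is a $\beta$ with $\alpha\leq\beta<\lambda_1$ such that
both belong to $V[G_\rho][D\restr\beta]$.

Let $c=D\restr[\beta+1,\lambda_1)$. By reindexing the coordinates, we regard $c$
as a filter on $\A_\rho$ that is generic over $V[G_\rho]$. Set
\[
N'=N[G_\rho][c],\qquad V^-=V[G_\rho][D\restr\beta][c].
\]
Note that $V[G_\rho][c]$ is the tail model $V^{\beta+1}$, and that $d_\beta$ is
$\Col(\rho^+,\gamma)^{V[G_\rho]}$-generic over $V^-$.

\medskip
\emph{Step 3: the forcing $\A_\kappa$.}
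In $V[G_\kappa]$, the set $\sigma_1[c]$ is a directed subset of $\A_\kappa$ of
cardinality $\lambda_1<\kappa$. Extend $G_\kappa$ to a generic $G_{\kappa+1}$
containing a lower bound for it. By (F4), $\sigma_1$ lifts in $V[G_{\kappa+1}]$
to
\[
\sigma_2:N'\to V_\chi[G_{\kappa+1}].
\]
Let $Y'=Y[G_{\kappa+1}]$. Then
\[
Y'=\{\sigma_2(f)(\rho): f\in N'\text{ is a function with domain }\rho\}.
\]
Indeed, the right-hand side is an elementary submodel which includes $Y$ and
contains $G_{\kappa+1}$, so it includes $Y'$. Conversely, if $\dot f\in N$ names
$f$, then $\sigma_2(f)$ is the value of $\sigma(\dot f)\in Y$ under
$G_{\kappa+1}$.

As $\A_\rho$ is $\rho^+$-closed, every function from $\rho$ to the ordinals in
$N'$ lies in $N[G_\rho]$. So every ordinal of $Y'$ has the form
$\sigma_1(f)(\rho)$, and belongs to $Y[G_\kappa]$. Thus
$Y'\cap\ORD=Y\cap\ORD$. Since $Y[G_\rho]$ contains an enumeration of $\T$, it
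follows that $\T\cap Y'=S$.

We claim that
\begin{equation}
B\cap S\in V^-\quad\text{for every }B\in Y'.\tag{$**$}
\end{equation}
Write $B=\sigma_2(g)(\rho)$ with $g\in N'\subseteq V^-$. For $t\in S$, the set
$\{\nu<\rho:f_t(\nu)\in g(\nu)\}$ lies in $N'$, and hence in $N[G_\rho]$. By the
elementarity of $\sigma_2$, it belongs to $U$ exactly when $t\in B$. Since $S$,
$g$, $U$ and the map $t\mapsto f_t$ all belong to $V^-$, so does $B\cap S$.

\medskip
\emph{Step 4: the forcing $\K$.}
Apply Lemma~\ref{absorb} in $V[G_\rho]$ to $S$ and $\Col(\rho^+,\gamma)$. This
gives a name in $V[G_\rho]$ whose value under $d_\beta$ is a descending sequence
$\langle t^i:i<\rho^+\rangle$ in $S$, meeting every dense subset of $S$ in
$V^-$.

Let $\mathcal D\in Y'$ be dense open in $\K$. The set
$B=\{t\in\T:t^D\in\mathcal D\}$ belongs to $Y'$, and is dense in $\T$ by
Lemma~\ref{proj}(1). By elementarity $B\cap S$ is dense in $S$, and it belongs
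to $V^-$ by ($**$). Hence $(t^i)^D\in\mathcal D\cap Y'$ for some $i$.

It remains to find a lower bound in $\K$ for the conditions $(t^i)^D$, and it is
here that the shape of the tail models matters. Each $t^i$ has length less than
$\alpha$. For every $\xi<\alpha$ we have $\xi<\beta$, so the coordinate
$d_\beta$ is added by $\A_\rho\restr[\xi,\lambda_1)$. We may therefore let
$q_\xi$ be an $\A_\rho\restr[\xi,\lambda_1)$-name for the union of the values of
the names $t^i_\xi$, taken over those $i<\rho^+$ for which $t^i_\xi$ is defined.
This is forced to be the union of a chain of at most $\rho^+$ conditions of
$\Col(\lambda_1,\delta)$, so $q_\xi\in\T_\xi$. These names are defined uniformly
in $V[G_\rho]$ from $\beta$ and the name given by Lemma~\ref{absorb}. Hence
$q=\langle q_\xi:\xi<\alpha\rangle$ belongs to $\T$, and $q^D\leq(t^i)^D$ for
all $i$.

Let $H$ be $\K$-generic over $V[G_{\kappa+1}]$ with $q^D\in H$. By (F5),
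$Y'[H]\cap\ORD=Y\cap\ORD$.

\medskip
\emph{Step 5: the forcing $\C$.}
In $V[G_{\kappa+1}]$, let $\T'=\Term(\K,\dot\C)$. This is a $\lambda_2$-closed
partial order of cardinality at most $\theta^\delta=\theta$, and it belongs to
$Y'$. Write $\T'=\sigma_2(f)(\rho)$ with $f\in N'$, and let
$\bar\theta=\sigma^{-1}(\theta)$. Recall that $\sigma_2(\lambda_1)=\lambda_2$.
After changing $f$ on a set not in $U$, we may assume that for every $\nu<\rho$,
the model $N'$ satisfies that $f(\nu)$ is a $\lambda_1$-closed partial order of
cardinality at most $\bar\theta$. Let
\[
S'=\prod_{\nu<\rho}f(\nu)
\]
be the full product, formed in $N'$.

By (F3), $N'$ is closed under $\gamma$-sequences in $V^{\beta+1}$, so $S'$ is
$\lambda_1$-closed in $V^{\beta+1}$. By Definition~\ref{ChangEmb}(4) we have
$|\bar\theta|=\delta$, so $S'$ has cardinality at most $\delta^\rho=\delta$
there. By Lemma~\ref{proj}(2), the coordinate $\beta+1$ of $H$ is generic over
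$V^{\beta+1}$ for $\Col(\lambda_1,\delta)^{V^{\beta+1}}$. Lemma~\ref{absorb},
applied in $V^{\beta+1}$, now gives a descending sequence
$\langle s^i:i<\lambda_1\rangle$ in $S'$ which belongs to $V[G_{\kappa+1}][H]$
and meets every dense subset of $S'$ in $V^{\beta+1}$. Let
\[
u^i=\sigma_2(s^i)(\rho).
\]
Then $\langle u^i:i<\lambda_1\rangle$ is a descending sequence in $\T'\cap Y'$.

Let $\mathcal D\in Y'[H]$ be dense open in $\C$. Choose a $\K$-name
$\dot{\mathcal D}\in Y'$ for it which is forced to be dense open. By (F2), the
set $B=\{u\in\T':\ \forces u\in\dot{\mathcal D}\}$ is dense in $\T'$, and it
belongs to $Y'$. So $B=\sigma_2(g)(\rho)$ for some $g\in N'$, and we may assume
that $g(\nu)$ is dense in $f(\nu)$ for every $\nu<\rho$. Then
$\prod_{\nu<\rho}g(\nu)$ is a dense subset of $S'$ lying in $N'$, so it contains
some $s^i$. For this $i$ we have $u^i\in B$, and therefore
$(u^i)^H\in\mathcal D\cap Y'[H]$.

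The sequence $\langle(u^i)^H:i<\lambda_1\rangle$ belongs to
$V[G_{\kappa+1}][H]$, in which $\C$ is $\lambda_2$-closed. So it has a lower
bound. Let $H'$ be $\C$-generic over $V[G_{\kappa+1}][H]$ and contain this
bound. By (F5), $Y'[H][H']\cap\ORD=Y\cap\ORD$.

\medskip
\emph{Step 6: the forcing $\L$.}
The order $\L$ belongs to $Y$ and has cardinality $\rho^+\leq\gamma$, so it is a
subset of $Y$. Hence any $\L$-generic satisfies the hypothesis of (F5). This
completes the choice of $G$ satisfying ($*$), and with it the proof.
\end{proof}

Combining Proposition~\ref{exists} with Theorem~\ref{forcing}, and restricting
$\Q$ below a suitable condition, we obtain our main result.

\begin{thm}\label{main}
Let $\rho$ be an almost huge cardinal and let $\mu<\rho$ be regular. There is a
partial order of cardinality less than $\rho$ which adds no sequences of length
less than $\mu$ and forces
\[
\pushQED{\qed}
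(\mu^{+3},\mu^{++},\mu^{+})\chang(\mu^{++},\mu^{+},\mu).\qedhere
\popQED
\]
\end{thm}

\begin{coroll}
If there is an almost huge cardinal, then for every $n<\omega$ there is a set
model of ZFC and Vop\v{e}nka's Principle in which
\[
(\omega_{n+3},\omega_{n+2},\omega_{n+1})\chang
(\omega_{n+2},\omega_{n+1},\omega_n).
\]
In particular, each of these instances of Chang's Conjecture is strictly weaker
in consistency strength than an almost huge cardinal.
\end{coroll}
\begin{proof}
An almost huge cardinal $\rho$ is a Vop\v{e}nka cardinal~\cite[\S24]{Kan03}, and
a Vop\v{e}nka cardinal remains one after forcing of smaller
cardinality~\cite{BT11}. Apply Theorem~\ref{main} with $\mu=\omega_n$. In the
extension, $V_\rho$ is a model of the stated theory. The consistency of that
theory is an arithmetical statement, so it already holds in the ground model.
\end{proof}

We do not claim that the hypothesis of Theorem~\ref{main} is close to optimal.
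Its role in Lemma~\ref{three} was to provide a single embedding $x$ with
extensions to every rank below the image of its critical point. The remaining
embeddings in that lemma are of the kind that Vop\v{e}nka cardinals supply in
abundance, which suggests the following question.

\begin{qn}
Is $(\omega_3,\omega_2,\omega_1)\chang(\omega_2,\omega_1,\omega)$ consistent
relative to a Vop\v{e}nka cardinal? In particular, does the existence of a
Vop\v{e}nka cardinal imply the existence of a Chang embedding?
\end{qn}

\end{document}
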